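\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ent}{\mathrm{Ent}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ph}{\varphi}

\title[Ballistic convergence for $\ph^4$ theories]{Ballistic convergence of Hamiltonian Monte Carlo for the $\ph^4_2$ and $\ph^4_3$ field theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Randomized Hamiltonian Monte Carlo (RHMC) and the kinetic Langevin diffusion are known to enjoy a diffusive-to-ballistic speedup for targets that are log-concave or nearly so. We prove this speedup for the $\ph^4$ quantum field theories in dimensions two and three, whose negative curvature diverges as the lattice spacing $a$ goes to zero. Throughout the high-temperature phase, both dynamics relax in $L^2$ at a rate independent of the volume. The rate is also independent of $a$ in dimension two, and is at least of order $\log^{-2}(1/a)$ in dimension three. On a fixed torus, for all values of the parameters, the relative entropy decays exponentially from every initial law, again at a rate that is uniform in $a$ in dimension two and polylogarithmic in dimension three. In particular, the dynamical critical exponent of RHMC in these continuum limits is $z=1$, against $z=2$ for the overdamped dynamics.
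\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection{Settings and objective}

Hamiltonian Monte Carlo was invented to simulate lattice field theories \cite{DKPR}. The hope is that inertia lets it equilibrate a correlation length of $n$ lattice sites in time $n$, where a diffusion needs time $n^2$. Rigorous versions of this speedup are now available for convex potentials. Interacting field theories, however, are far from convex: renormalization forces their bare mass to $-\infty$. We treat the two basic examples.

Let $d\in\{2,3\}$, $a\in(0,1/4]$ and $L\ge1$, with $L/a$ an even integer, and let $\Lambda=a\mathbb Z^d/L\mathbb Z^d$. For functions on $\Lambda$ we write $\int f=a^d\sum_xf(x)$, and $\|f\|_p$ for the corresponding norms. We set $\tau_if=f(\cdot+ae_i)$, $\partial_i=(\tau_i-1)/a$ and $-\Delta=\partial^*\partial$. The operator $G_M=(M-\Delta)^{-1}$ has a convolution kernel, also denoted $G_M$. Given $\lambda>0$ and $m\in\R$, the $\ph^4_d$ measure is the probability $\nu\propto e^{-U}$ on the Euclidean space $\X=L^2(\Lambda)$, where
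\begin{equation}\label{eq:U}
U(\ph)=\int\Big(\frac12|\partial\ph|^2+\frac{m_a}2\ph^2+\frac\lambda4\ph^4\Big),\qquad m_a=m-3\lambda G_1(0)+6\lambda^2\int G_1^3 .
\end{equation}
This is the usual choice of counterterms, which produces a non-Gaussian limit as $a\to0$.

Let $\nabla$ denote the gradient on $\X$, $\kappa$ the standard Gaussian measure on $\X$, and $\mu=\nu\otimes\kappa$. For $\gamma>0$ we consider the generator
\begin{equation}\label{eq:gen}
\mathcal L=v\cdot\nabla_\ph-\nabla U\cdot\nabla_v+\gamma\mathcal S
\end{equation}
in two cases.
\begin{itemize}
\item \emph{RHMC}: $\mathcal S=\Pi_v-\mathrm{Id}$, where $\Pi_v$ integrates $v$ against $\kappa$. The field solves the cubic wave equation, and its velocity is redrawn at rate $\gamma$.
\item \emph{Kinetic Langevin diffusion}: $\mathcal S=-\nabla_v^*\nabla_v$ is the Ornstein--Uhlenbeck generator. This is the lattice version of
\begin{equation}\label{eq:spde}
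\ddot\ph+\gamma\dot\ph-\Delta\ph+m_a\ph+\lambda\ph^3=\sqrt{2\gamma}\,\times\text{space-time white noise},
\end{equation}
known as canonical stochastic quantization \cite{RSS} or the hyperbolic $\Phi^4_d$ model.
\end{itemize}
Both preserve $\mu$. The waves have frequencies up to order $1/a$, so one unit of time corresponds to $1/a$ units of lattice time. For the overdamped diffusion it corresponds to $1/a^2$ units. Proving the speedup therefore amounts to proving a convergence rate that does not degenerate polynomially as $a\to0$.

The rest of this introduction reviews earlier work and states the results. Theorem~\ref{thm:L2} is proved in Section~\ref{sec:L2} and Theorem~\ref{thm:KL} in Section~\ref{sec:KL}. Section~\ref{sec:open} lists what remains open.

\subsection{Known results}

Suppose that $\nu$ has Poincar\'e constant $\rho$ and that $\nabla^2U\ge-K$. With the best choice of $\gamma$, the $L^2$ rate is at least of order $\rho/\sqrt{\rho+K}$, both for the Langevin diffusion \cite{CLW} and for RHMC \cite{LW}; see also \cite{EL}. In relative entropy, Lu \cite{Lu} obtained the rate $\sqrt\rho$ for the Langevin diffusion when $U$ is convex and $\rho$ is the log-Sobolev constant. Monmarch\'e and Wang \cite{MW} proved the same for RHMC, allowed $K<\rho$, and asked whether this restriction can be weakened. Li and Lu \cite{LL1,LL2} developed space-time inequalities for convex potentials, and for semiconvex ones with a compatible Talagrand inequality.

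For \eqref{eq:U} the Hessian at $\ph=0$ is $-\Delta+m_a$. Hence $K$ is of order $\log(1/a)$ if $d=2$ and of order $1/a$ if $d=3$, while $\rho$ is of order one. The condition $K<\rho$ fails, and the bound $\rho/\sqrt{\rho+K}$ tends to zero in both dimensions. In dimension three it gives the rate $a^{1/2}$, that is, $z\le3/2$.

In the physics literature, $z=1$ was computed for the free field by Kennedy and Pendleton \cite{KP}. It cannot be taken for granted in the presence of interactions: L\"uscher and Schaefer \cite{LS} argue that in four dimensions HMC falls back to the diffusive value $z=2$.

The overdamped dynamics is well understood. Tsatsoulis and Weber \cite{TW} proved a spectral gap on the two-dimensional torus. Bauerschmidt and Dagallier \cite{BD} proved the log-Sobolev inequality in dimensions two and three. For the wave equation \eqref{eq:spde} on the two-dimensional torus, global dynamics were constructed in \cite{GKOT}, and Tolomeo \cite{To} proved ergodicity, without a rate. In dimension three, invariance of the Gibbs measure under the undamped flow was established in \cite{BDNY}. We are not aware of a convergence rate for \eqref{eq:gen} that is uniform in the cutoff in dimension two, or subpolynomial in the cutoff in dimension three.

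\subsection{Notations and results}

Let $p_t=g_t\mu$ be the law of the process at time $t$. We write $\ent(g)=\int g\log g\dd\mu$, so that $\KL(p_t\|\mu)=\ent(g_t)$, and $\chi^2(p_t\|\mu)=\|g_t-1\|^2_{L^2(\mu)}$. The chain rule gives $\ent=\ent_\ph+\ent_v$. Here $\ent_\ph$ is the relative entropy of the field marginal, and $\ent_v$ is the mean relative entropy of the velocity given the field. Finally, we put
\[
\ell=1\quad\text{if }d=2,\qquad\qquad \ell=\log(1/a)\quad\text{if }d=3 .
\]

\begin{assumption}\label{ass}
The measure $\nu$ satisfies a logarithmic Sobolev inequality (LSI) with constant $\rho>0$: for all Lipschitz $F$ with $\E_\nu F^2=1$, we have $\E_\nu[F^2\log F^2]\le\frac2\rho\E_\nu|\nabla F|^2$.
\end{assumption}

By \cite[Theorem 1.1]{BD}, Assumption~\ref{ass} holds with $\rho$ depending only on $\lambda$, $m$ and an upper bound on the susceptibility $\int\E_\nu[\ph(0)\ph(\cdot)]$. As stated there, this covers two situations: all $\lambda>0$ and $m\in\R$ on any fixed torus, uniformly in $a$; and the whole high-temperature phase, uniformly in $a$ and $L$.

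In what follows, $c$ and $C$ denote positive constants that depend only on $d,\lambda,m,\rho,\gamma$. They never depend on $a$ or $L$. Both theorems hold for RHMC and for the Langevin diffusion, and for every $\gamma>0$.

\begin{theorem}\label{thm:L2}
Under Assumption~\ref{ass}, for every initial law $p_0$ and all $t\ge0$,
\[
\chi^2(p_t\|\mu)\le3\exp\Big(-\frac{ct}{\ell^2}\Big)\chi^2(p_0\|\mu).
\]
\end{theorem}

The second result does not require a warm start.

\begin{theorem}\label{thm:KL}
Under Assumption~\ref{ass}, for every initial law $p_0$ and all $t\ge0$,
\begin{align}
\KL(p_t\|\mu)&\le2\exp\Big(-\frac{ct}{L^d\ell^6}\Big)\KL(p_0\|\mu),\label{eq:KL1}\\
\KL(p_t\|\mu)&\le2e^{-ct}\,\KL(p_0\|\mu)+CL^d\ell^4 .\label{eq:KL2}
\end{align}
\end{theorem}

On a fixed torus, \eqref{eq:KL1} is the entropic speedup of \cite{Lu,MW}, up to logarithms if $d=3$, for targets with $K/\rho\to\infty$.

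\begin{remark}[The exponent $z$]
Let $t_{\rm rel}$ be the first time at which the semigroup halves the $L^2(\mu)$ norm of every centred function. Theorem~\ref{thm:L2} gives $t_{\rm rel}\le C\ell^2$. Conversely, the observable $F=\int\ph$ has $\|\mathcal LF\|^2=L^d$, and $\|F\|^2\ge cL^d/\ell$ by \eqref{eq:CR} below. Hence $t_{\rm rel}\ge c\ell^{-1/2}$. The same observable shows that the overdamped spectral gap lies between $\rho$ and $C\ell$. In lattice units the two relaxation times are therefore $a^{-1+o(1)}$ and $a^{-2+o(1)}$. For $d=2$ they are exactly of order $a^{-1}$ and $a^{-2}$.
\end{remark}

\begin{remark}[Cold start]
The free field $p_0=\mathcal N(0,G_1)\otimes\kappa$ is easy to sample and has $\KL(p_0\|\mu)\le CL^da^{-2}$. On a fixed torus, \eqref{eq:KL1} shows that it reaches entropy $\varepsilon$ in time $O(\ell^6\log\frac1{a\varepsilon})$.
\end{remark}

\begin{remark}[Continuum limit]
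For $d=2$, Theorem~\ref{thm:L2} bounds the correlation between any observable of the stationary process at time $0$ and any observable at time $t$ by $2e^{-ct}$. For bounded continuous observables this bound passes to limits in law. So every limit point as $a\to0$, in finite volume or in infinite volume at high temperature, mixes exponentially fast. We do not study the identification of these limit points with solutions of \eqref{eq:spde}.
\end{remark}

The proofs rest on the fact that the Hessian
\[
\nabla^2U(\ph)=-\Delta+m_a+3\lambda\ph^2
\]
is a random Schr\"odinger operator, which is very negative only where $\ph$ is abnormally small. We show that small values of $\ph^2$ are no more likely under $\nu$, in the sense of Laplace transforms, than for a Gaussian field (Lemma~\ref{lem:dom}). This comparison is valid although the $\ph^4_3$ measure becomes singular with respect to the free field. The Feynman--Kac formula transfers it to the bottom of the spectrum, so that no expansion of $\nu$ is needed.

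Several ingredients are borrowed. The use of random walks goes back to \cite{BFS}. The Gaussian estimate follows Nelson's idea \cite{Ne}, in the variational form of \cite{BG}. Absorbing an unbounded curvature by a functional inequality is in the spirit of \cite{CFG,CGMZ,GLWZ}. The $L^2$ corrector is that of \cite{DMS}. Lemma~\ref{lem:defective} is Lu's second-variation computation \cite{Lu} (see also \cite{MW,LL2}), with the convexity defect kept. Lemma~\ref{lem:tight} is an analogue, for non-reversible kernels, of Rothaus' tightening of a defective LSI \cite{Ro}.

\section{Proof of Theorem \ref{thm:L2}: Relaxation in $L^2$}\label{sec:L2}

\subsection{Preliminary lemmas}

Write $\int_k=L^{-d}\sum_k$ for sums over the dual torus, and $\omega(k)\asymp|k|^2$ for the symbol of $-\Delta$. Since $L\ge1$ and $d\le3$, comparison with integrals gives, for $N\ge1$,
\begin{equation}\label{eq:sums}
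\int_k\frac1{(N^2+\omega)^2}\le\frac CN,\qquad\int_k\frac{N^4}{(N^2+\omega)^2(1+\omega)}\le CN,\qquad\int G_1^3\le C\ell .
\end{equation}
For the last bound, note that the Fourier transform of $G_1(\cdot)^2$ is at most $C(1+|k|)^{-1}$. We also use the Sobolev inequality $\|f\|_6\le C\|f\|_{H^1}$, where $\|f\|_{H^1}^2=\|f\|_2^2+\|\partial f\|_2^2$, and the product rule
\begin{equation}\label{eq:leib}
\partial_i(h\psi^2)=(\partial_ih)\,\tau_i\psi^2+h\,(\partial_i\psi)(\psi+\tau_i\psi).
\end{equation}

Fix a family of at most $CL^d$ cubes $B\subset\Lambda$ of side at most $4$, and functions $\chi_B$ supported in $B$, with $\sum_B\chi_B^2=1$ and $|\partial\chi_B|\le C$. Let $B^+$ be $B$ together with its neighbouring sites. We arrange that each site lies in at most $C$ of the sets $B^+$.

\begin{lemma}\label{lem:moments}
There is $M$ with $1\le M\le C\ell$ such that $m_a+3\lambda\E_\nu\ph(x)^2\le M$ for all $x$. Moreover, for every $q<\infty$ and $f\in\X$,
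\begin{equation}\label{eq:lin}
\Big\|\int f\ph\Big\|_{L^q(\nu)}\le C_q\Big(\int f\,G_1f\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The measure $\nu$ is even and translation invariant. For all $f$,
\[
\E_\nu\,e^{\int f\ph}\le e^{\|f\|_2^2/(2\rho)},\qquad \E_\nu\,e^{\int\partial f\cdot\partial\ph}\le e^{\|\partial f\|_2^2/2}.
\]
The first bound is Herbst's consequence of the LSI. The second is the Gaussian domination bound of Fr\"ohlich, Simon and Spencer \cite{FSS}, valid for nearest-neighbour ferromagnets on a torus of even side. Writing $\int f\ph=\int(G_1f)\ph+\int\partial G_1f\cdot\partial\ph$ gives \eqref{eq:lin}.

The two bounds also show that the covariance of $\nu$ has symbol at most
\[
\min(\rho^{-1},\omega^{-1})\le(1+\omega)^{-1}+C(1+\omega)^{-2}.
\]
Hence $\E_\nu\ph(x)^2\le G_1(0)+C$, and we conclude by \eqref{eq:U} and \eqref{eq:sums}.
\end{proof}

From now on $Z$ is the centred Gaussian field with covariance $G_M$. The next lemma is the key comparison.

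\begin{lemma}\label{lem:dom}
For every $w:\Lambda\to[0,\infty)$, we have $\E_\nu\,e^{-\frac12\int w\ph^2}\le\E\,e^{-\frac12\int wZ^2}$.
\end{lemma}

\begin{proof}
Let $\nu_t\propto e^{-U_t}$, where $U_t=U+\frac t2\int w\ph^2$. This is a ferromagnet with even single-site measures. By the second Griffiths inequality \cite{Gi}, $\mathrm{Cov}_{\nu_t}(\ph(x)^2,\ph(y)^2)\ge0$. So $\E_{\nu_t}\ph(x)^2$ is nonincreasing in $t$, and Lemma~\ref{lem:moments} gives
\[
\E_{\nu_t}\nabla^2U_t\le M-\Delta+tw .
\]
Integration by parts gives $\E_{\nu_t}[\ph\otimes\nabla U_t]=\mathrm{Id}$ and $\E_{\nu_t}[\nabla U_t\otimes\nabla U_t]=\E_{\nu_t}\nabla^2U_t$. The Cram\'er--Rao inequality follows:
\begin{equation}\label{eq:CR}
\mathrm{Cov}(\nu_t)\ge\big(\E_{\nu_t}\nabla^2U_t\big)^{-1}\ge(M-\Delta+tw)^{-1}.
\end{equation}
Therefore
\[
\frac{\mathrm d}{\mathrm dt}\log\E_\nu\,e^{-\frac t2\int w\ph^2}=-\frac12\tr\big(w\,\mathrm{Cov}(\nu_t)\big)\le-\frac12\tr\big(w(M-\Delta+tw)^{-1}\big).
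\]
The right-hand side is the same derivative for $Z$. Integrate over $t\in[0,1]$.
\end{proof}

For dyadic $N\ge1$ we split a field $\ph$ as
\[
\ph=\ph_N+\partial^*\Xi_N,\qquad\ph_N=N^2G_{N^2}\ph,\qquad\Xi_N=\partial G_{N^2}\ph .
\]
We measure the pieces by
\[
Y_B(\ph)=\sum_N\Big(N^{-13/24}\|\ph_N\|_{L^{24}(B^+)}+N^{11/24}\|\Xi_N\|_{L^{24}(B^+)}\Big).
\]
By \eqref{eq:lin} and \eqref{eq:sums}, the variables $\ph_N(x)$ and $\Xi_N(x)$ have $L^q(\nu)$ norms at most $C_qN^{1/2}$ and $C_qN^{-1/2}$. The same holds for $Z$, since $G_M\le G_1$. Minkowski's inequality gives, for all $q<\infty$,
\begin{equation}\label{eq:Y}
\E_\nu Y_B(\ph)^q+\E\,Y_B(Z)^q\le C_q .
\end{equation}

\subsection{The Hessian as a random Schr\"odinger operator}

Put $W(\ph)=3\lambda(\ph^2-G_M(0))$. For $\beta>0$ define
\[
e_{B,\beta}(\ph)=\sup\Big\{-\beta\|\partial\psi\|_2^2-\int W(\ph)\psi^2:\ \psi\text{ supported in }B,\ \|\psi\|_2=1\Big\},
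\]
and let $e_B=\max(e_{B,1/2},0)$.

\begin{lemma}\label{lem:schr}
For every $\theta>0$, we have $\log\E_\nu\,e^{\theta e_B}\le C_\theta\ell^2$. Moreover, for all $\ph,\xi\in\X$,
\begin{equation}\label{eq:hess}
\xi\cdot\nabla^2U(\ph)\xi\ge\frac12\|\partial\xi\|_2^2-C\ell\|\xi\|_2^2-\sum_Be_B(\ph)\|\chi_B\xi\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: localization.} By \eqref{eq:sums}, $G_1(0)-G_M(0)\le M\int_k(1+\omega)^{-2}\le C\ell$. Hence $\nabla^2U\ge-\Delta+W-C\ell$. Since $\sum_B\chi_B^2=1$,
\[
\sum_B\|\partial(\chi_B\xi)\|_2^2=\|\partial\xi\|_2^2+\sum_{B,i}\int(\partial_i\chi_B)^2\xi\,\tau_i\xi\le\|\partial\xi\|_2^2+C\|\xi\|_2^2 .
\]
Applying the definition of $e_{B,1/2}$ to each $\chi_B\xi$ gives \eqref{eq:hess}.

\smallskip
\emph{Step 2: reduction to the Gaussian field.} Let $\Delta_B$ be the restriction of $\Delta$ to functions supported in $B$, and let $H(\ph)=-\frac12\Delta_B+W(\ph)$. By the Feynman--Kac formula, $\tr e^{-\theta H(\ph)}$ is a mixture of functions $e^{-\frac12\int w\ph^2}$ with $w\ge0$, with nonnegative weights that do not depend on $\ph$. Indeed, $w$ is a multiple of the local time of a random walk loop in $B$. Lemma~\ref{lem:dom} therefore gives
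\[
\E_\nu\,e^{\theta e_{B,1/2}}\le\E_\nu\tr e^{-\theta H(\ph)}\le\E\tr e^{-\theta H(Z)} .
\]
Now $H(Z)\ge-\frac14\Delta_B-e_{B,1/4}(Z)$, and $\tr e^{\theta\Delta_B/4}\le C\int_ke^{-\theta\omega/4}\le C_\theta$. By the min-max principle,
\[
\E_\nu\,e^{\theta e_{B,1/2}}\le C_\theta\,\E\,e^{\theta e_{B,1/4}(Z)}.
\]
The Cameron--Martin norm of $Z$ dominates $\|\cdot\|_{H^1}$. The Gibbs variational principle and Talagrand's Gaussian transport inequality \cite{Ta} then yield
\begin{equation}\label{eq:var}
\log\E\,e^{\theta e_{B,1/4}(Z)}\le\E\sup_h\Big\{\theta e_{B,1/4}(Z+h)-\frac12\|h\|_{H^1}^2\Big\}.
\end{equation}

\emph{Step 3: a pathwise bound.} Fix $h$, and fix $\psi$ supported in $B$ with $\|\psi\|_2=1$. Put $P=\|\psi\|_{H^1}+\|h\|_{H^1}\ge1$. By Sobolev and interpolation, $\|\psi\|_r\le CP^{3/2-3/r}$ for $2\le r\le6$. We have
\[
\frac{W(Z+h)}{3\lambda}=\big(Z^2-G_M(0)\big)+\big(2Zh+h^2\big),
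\]
and we treat the two brackets separately.

Let $\Theta=G_1(Z^2-G_M(0))$ and $X=\|\Theta\|_{L^6(B^+)}+\|\partial\Theta\|_{L^6(B^+)}$. Wick's formula and $0\le G_M(\cdot)\le G_1(\cdot)$ give
\[
\E\big[\Theta(x)^2+|\partial\Theta(x)|^2\big]=2\int G_1G_M^2\le C\ell .
\]
These variables lie in the second Wiener chaos, so $\E X^4\le C\ell^2$ by hypercontractivity. Also
\[
\Big|\int(Z^2-G_M(0))\psi^2\Big|=\Big|\int\Theta\psi^2+\partial\Theta\cdot\partial(\psi^2)\Big|\le CX\|\psi\|_{H^1}\|\psi\|_3\le CXP^{3/2}.
\]

For the second bracket we complete the square at low frequencies:
\[
2Zh+h^2\ge-Z_N^2+2h\,\partial^*\Xi_N .
\]
Write $Y=Y_B(Z)$. H\"older's inequality and \eqref{eq:leib} give
\begin{align*}
\int Z_N^2\psi^2&\le Y^2N^{13/12}\|\psi\|_{24/11}^2\le CY^2N^{13/12}P^{1/4},\\
\Big|\int\Xi_N\cdot\partial(h\psi^2)\Big|&\le CYN^{-11/24}\big(\|\partial h\|_2\|\psi\|_{48/11}^2+\|h\|_6\|\partial\psi\|_2\|\psi\|_{24/7}\big)\\
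&\le CYN^{-11/24}P^{21/8}.
\end{align*}
Choose $N\asymp P^{3/2}$. Both lines are then at most $C(1+Y^2)P^{31/16}$. By Young's inequality, for every $\varepsilon>0$,
\[
-\int W(Z+h)\psi^2\le\varepsilon P^2+C_\varepsilon(1+X^4+Y^{64}).
\]
Take $\varepsilon=\min(\frac18,\frac1{4\theta})$, so that $\varepsilon P^2\le\frac14(1+\|\partial\psi\|_2^2)+\frac1{2\theta}\|h\|_{H^1}^2$. The supremum in \eqref{eq:var} is then at most $C_\theta(1+X^4+Y^{64})$. By \eqref{eq:Y}, its expectation is at most $C_\theta\ell^2$.
\end{proof}

Let $A=\nabla^*\nabla$ be the nonnegative overdamped generator on $L^2(\nu)$. It is essentially self-adjoint on $C_c^\infty(\X)$, and its spectral gap is at least $\rho$. In the rest of this section, $\|\cdot\|$ is the norm of $L^2(\nu)$ or $L^2(\mu)$, and matrices carry the Hilbert--Schmidt norm.

\begin{lemma}\label{lem:H2}
For every $u$ in the domain of $A$, we have $\|\nabla^2u\|\le C\ell\|Au\|$.
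\end{lemma}

\begin{proof}
It suffices to treat $u\in C_c^\infty(\X)$. Let $F_B(\ph)=\|\chi_B\nabla u(\ph)\|_2$. Then $\sum_BF_B^2=|\nabla u|^2$ and $\sum_B|\nabla F_B|^2\le|\nabla^2u|^2$. Take $\theta=4/\rho$. The entropy inequality, the LSI and Lemma~\ref{lem:schr} give
\[
\E_\nu[e_BF_B^2]\le\frac2{\theta\rho}\|\nabla F_B\|^2+\frac{\log\E_\nu e^{\theta e_B}}\theta\|F_B\|^2\le\frac12\|\nabla F_B\|^2+C\ell^2\|F_B\|^2 .
\]
Summing over $B$ costs no factor of the volume. Bochner's identity and \eqref{eq:hess} yield
\[
\|Au\|^2=\|\nabla^2u\|^2+\E_\nu[\nabla u\cdot\nabla^2U\,\nabla u]\ge\frac12\|\nabla^2u\|^2-C\ell^2\|\nabla u\|^2 .
\]
Finally, $\|\nabla u\|^2\le\rho^{-1}\|Au\|^2$.
\end{proof}

\subsection{Conclusion}

Let $f_t=e^{t\mathcal L^*}f_0$, where $f_0$ is centred and belongs to the domain of $\mathcal L^*$. Put
\[
r=\Pi_vf,\qquad f^\perp=f-r,\qquad j=\Pi_v(vf),\qquad u=A^{-1}r,\qquad\mathcal C=\langle j,\nabla u\rangle .
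\]
Then $\|j\|\le\|f^\perp\|$ and $\|\nabla u\|\le\rho^{-1/2}\|r\|$. For both dynamics, $\frac{\mathrm d}{\mathrm dt}\|f\|^2\le-2\gamma\|f^\perp\|^2$.

For a test function $b\in C_c^\infty(\X)$,
\[
\mathcal Lb=v\cdot\nabla b,\qquad\mathcal L(v\cdot\nabla b)=(v\otimes v-\mathrm{Id}):\nabla^2b-Ab-\gamma\,v\cdot\nabla b .
\]
The first identity gives $\partial_tr=\nabla^*j$. Thus $\nabla\partial_tu$ is the orthogonal projection of $j$ onto gradients. By Lemma~\ref{lem:H2}, the weak form of the second identity extends to all $b$ in the domain of $A$. Hence
\[
\frac{\mathrm d}{\mathrm dt}\mathcal C=\langle j,\nabla\partial_tu\rangle+\big\langle f^\perp,(v\otimes v-\mathrm{Id}):\nabla^2u\big\rangle-\|r\|^2-\gamma\mathcal C .
\]
Since $\|(v\otimes v-\mathrm{Id}):\nabla^2u\|=\sqrt2\|\nabla^2u\|\le C\ell\|r\|$, we obtain
\[
\frac{\mathrm d}{\mathrm dt}\mathcal C\le C\ell^2\|f^\perp\|^2-\frac12\|r\|^2 .
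\]
Let $\mathcal H=\|f\|^2+\varepsilon\mathcal C$, with $\varepsilon=c/\ell^2$ and $c$ small. Then $\frac12\|f\|^2\le\mathcal H\le\frac32\|f\|^2$ and $\frac{\mathrm d}{\mathrm dt}\mathcal H\le-\frac\varepsilon2\|f\|^2$. By Gr\"onwall's lemma and density,
\begin{equation}\label{eq:L2}
\|e^{t\mathcal L^*}f_0\|^2\le3e^{-\varepsilon t/3}\|f_0\|^2\qquad\text{for all centred }f_0\in L^2(\mu).
\end{equation}
This proves Theorem~\ref{thm:L2}.\qed

\section{Proof of Theorem \ref{thm:KL}: Relaxation in Entropy}\label{sec:KL}

We first prove entropy decay up to an additive error, and then remove the error using \eqref{eq:L2}.

\subsection{The convexity defect}

Let $\mathfrak d(\ph)\ge0$ be the largest amount by which a tangent plane of $U$ passes above its graph at $\ph$:
\[
\mathfrak d(\ph)=\sup_{y\in\X}\big\{U(y)+\nabla U(y)\cdot(\ph-y)-U(\ph)\big\},\qquad D=\E_\nu\mathfrak d .
\]
The point is that only the mean of $\mathfrak d$ under $\nu$ will matter, however far the law of the process is from equilibrium.

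\begin{lemma}\label{lem:defect}
We have $D\le CL^d\ell^4$.
\end{lemma}

\begin{proof}
With $y=\ph+\xi$, Taylor's formula shows that $-\mathfrak d(\ph)$ is the infimum over $\xi$ of
\[
\int_0^1s\,\xi\cdot\nabla^2U(\ph+s\xi)\xi\dd s=\frac12\,\xi\cdot\nabla^2U(\ph)\xi+2\lambda\int\ph\xi^3+\frac{3\lambda}4\int\xi^4 .
\]
Let $\mathcal K=C\ell+\sum_Be_B\chi_B^2$, with $C$ as in \eqref{eq:hess}. Using \eqref{eq:hess} and $\frac12\mathcal K\xi^2\le\frac\lambda4\xi^4+\frac1{4\lambda}\mathcal K^2$, this expression is at least
\begin{equation}\label{eq:breg}
\frac14\|\partial\xi\|_2^2+\frac\lambda2\|\xi\|_4^4-\frac1{4\lambda}\int\mathcal K^2-2\lambda\Big|\int\ph\xi^3\Big| .
\end{equation}
Lemma~\ref{lem:schr} implies $\E_\nu e_B^2\le C\ell^4$. Hence $\E_\nu\int\mathcal K^2\le CL^d\ell^4$.

For the cubic term write $\xi^3=\sum_B\xi\psi_B^2$ with $\psi_B=\chi_B\xi$, and set
\[
P_B^2=1+\int_{B^+}(|\partial\xi|^2+\xi^4).
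\]
We have $\|\psi_B\|_4\le P_B^{1/2}$ and $\|\psi_B\|_{H^1}\le CP_B$. So $\|\psi_B\|_r\le CP_B^{2-6/r}$ for $4\le r\le6$. With $Y_B=Y_B(\ph)$, H\"older's inequality and \eqref{eq:leib} give
\begin{align*}
\Big|\int\ph_N\,\xi\psi_B^2\Big|&\le CY_BN^{13/24}P_B^{3/2},\\
\Big|\int\Xi_N\cdot\partial(\xi\psi_B^2)\Big|&\le CY_BN^{-11/24}\big(P_B\|\psi_B\|_{48/11}^2+P_B^{3/2}\|\psi_B\|_{24/5}\big)\le CY_BN^{-11/24}P_B^{9/4}.
\end{align*}
Choosing $N\asymp P_B^{3/4}$, we get
\[
\Big|\int\ph\,\xi\psi_B^2\Big|\le CY_BP_B^{61/32}\le\varepsilon P_B^2+C_\varepsilon Y_B^{64/3}.
\]
Since $\sum_BP_B^2\le C(L^d+\|\partial\xi\|_2^2+\|\xi\|_4^4)$, for small $\varepsilon$ the first two terms of \eqref{eq:breg} absorb all dependence on $\xi$. Thus
\[
\mathfrak d\le C\Big(L^d+\int\mathcal K^2+\sum_BY_B^{64/3}\Big),
\]
and \eqref{eq:Y} concludes the proof.
\end{proof}

\subsection{Entropy decay with a defect}

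\begin{lemma}\label{lem:defective}
For every probability density $g_0$ and every $T\ge1$,
\[
\ent(g_T)\le\frac CT\ent(g_0)+2D .
\]
\end{lemma}

\begin{proof}
By truncation and lower semicontinuity of the entropy, we may assume that $g_0$ is bounded above and bounded away from zero. The same bounds then hold for $g_t$. For both dynamics (see \cite{Lu,MW}), the entropy is nonincreasing and
\begin{equation}\label{eq:diss}
\gamma\int_0^T\ent_v(g_t)\dd t\le\ent(g_0).
\end{equation}
We also use Talagrand's inequality $\mathcal W_2^2(\cdot,\nu)\le\frac2\rho\KL(\cdot\|\nu)$, which follows from the LSI \cite{OV}.

\smallskip
\emph{Step 1: mollification.} Let $(\ph_t,v_t)$ be the process, $\zeta\sim\kappa$ an independent variable, and $\delta>0$. Let $q_t$ be the Lebesgue density of $\ph_t+\delta\zeta$. Conditionally on $\ph_t+\delta\zeta=y$, let $u_t(y)$ and $\Sigma_t(y)$ be the mean and covariance of $v_t$, and let $F_t(y)$ be the mean of $\nabla U(\ph_t)$. Dynkin's formula gives, for both dynamics,
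\[
\partial_tq+\dv(qu)=0,\qquad q\alpha=-\dv(q\Sigma)-qF-\gamma qu,\qquad\text{where }\alpha=\partial_tu+(u\cdot\nabla)u .
\]

The two-sided bounds on $g_t$ have three consequences. First, $u$ and $\Sigma$ are bounded. Second, $q$ has moments of all orders. Third, the conditional moments of $(\ph_t,v_t)$ grow at most polynomially in $y$, since this is true at equilibrium. The derivatives of $u$, $\Sigma$ and $\log q$ in $(t,y)$ are polynomials in $y$ and in such conditional moments, so they also grow at most polynomially. All these bounds are uniform in $t$; their dependence on $\delta$, $a$ and $L$ plays no role.

In particular, the flow of $u$ from time $t$ to time $t+h$ is global and pushes $q_t$ to $q_{t+h}$. It equals $y+hu+\frac{h^2}2\alpha$ up to an error $O(|h|^3)$ in $L^2(q_t)$.

\smallskip
\emph{Step 2: second variation.} Let $\mathcal D_\delta(t)=\frac12\mathcal W_2^2(q_t,\nu)$, and let $\mathsf T$ be the Brenier map from $q_t$ to $\nu$. Coupling the flow with $\mathsf T$ gives
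\[
\mathcal D_\delta(t+h)+\mathcal D_\delta(t-h)-2\mathcal D_\delta(t)\le h^2I(t)+O(|h|^3),\qquad I=\int\big(|u|^2+(y-\mathsf T)\cdot\alpha\big)\,q .
\]
The map $\mathsf T$ is the gradient of a finite convex function. Its distributional derivative is therefore at least its absolutely continuous part $J$. Integrating by parts against a cutoff, and then removing the cutoff, gives
\[
-\int(y-\mathsf T)\cdot\dv(q\Sigma)\le\int(\mathrm{Id}-J):\Sigma\;q .
\]
The Monge--Amp\`ere equation $q=\nu(\mathsf T)\det J$ holds almost everywhere \cite[Theorem 4.8]{Vi}. Hence
\[
\int\log\det J\;q=\KL(q\|\nu)+\int\big(U(\mathsf T)-U(y)\big)\,q .
\]
For positive definite matrices, $\log\det(J\Sigma)\le J:\Sigma-\dim\X$. Consequently
\[
|u|^2+(\mathrm{Id}-J):\Sigma+\log\det J\le|u|^2+\tr\Sigma-\dim\X-\log\det\Sigma=2\KL\big(\mathcal N(u,\Sigma)\|\kappa\big).
\]
Among laws with given mean and covariance, the Gaussian one minimizes $\KL(\cdot\|\kappa)$. By convexity of the entropy, the right-hand side thus has $q$-integral at most $2\ent_v(g_t)$. In particular, $\int|u|^2q\le2\ent_v(g_t)$. Collecting terms,
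\begin{align*}
I\le{}&2\ent_v(g_t)-\KL(q\|\nu)+\int\big(U(y)+\nabla U(y)\cdot(\mathsf T-y)-U(\mathsf T)\big)\,q\\
&-\gamma\int(y-\mathsf T)\cdot u\;q+\int(y-\mathsf T)\cdot(\nabla U-F)\,q .
\end{align*}

The first integral is at most $\int\mathfrak d(\mathsf T)\,q=D$, because $\mathsf T$ pushes $q$ to $\nu$. By the Cauchy--Schwarz and Talagrand inequalities, the friction term is at most $\frac12\KL(q\|\nu)+\frac{2\gamma^2}\rho\ent_v(g_t)$. The last integral tends to zero as $\delta\to0$, uniformly in $t$, since
\[
\int|\nabla U-F|^2q\le\E|\nabla U(\ph_t+\delta\zeta)-\nabla U(\ph_t)|^2 .
\]
Now let $h\to0$, and then $\delta\to0$ using lower semicontinuity and Fatou's lemma. The function $\mathcal D(t)=\frac12\mathcal W_2^2(\mathrm{Law}(\ph_t),\nu)$ satisfies, in the sense of distributions,
\begin{equation}\label{eq:evi}
\mathcal D''\le C\,\ent_v(g_t)-\frac12\ent(g_t)+D .
\end{equation}

\emph{Step 3: integration in time.} Take $\sigma\in C_c^\infty(0,T)$ with $0\le\sigma\le2/T$, $\int\sigma=1$ and $\int|\sigma''|\le C/T^2$. Test \eqref{eq:evi} against $\sigma$, and use \eqref{eq:diss} and $\mathcal D\le\ent(g_0)/\rho$. This gives
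\[
\frac12\ent(g_T)\le\frac12\int\sigma(t)\,\ent(g_t)\dd t\le\Big(\frac CT+\frac C{T^2}\Big)\ent(g_0)+D .\qedhere
\]
\end{proof}

\subsection{Removing the defect}

\begin{lemma}\label{lem:tight}
Let $\eta=1/100$ and $s\ge100$. Let $P$ be a positive operator on $L^1(\mu)$ that preserves constants and integrals. Suppose that
\begin{enumerate}
\item[(a)] $\ent(Pg)\le\eta\,(\ent(g)+s)$ for every probability density $g$;
\item[(b)] $\|Pf\|_{L^2(\mu)}\le e^{-s}\|f\|_{L^2(\mu)}$ for every centred $f\in L^2(\mu)$.
\end{enumerate}
Then $\ent(Pg)\le\frac12\ent(g)$ for every probability density $g$.
\end{lemma}

\begin{proof}
All integrals are against $\mu$. Let $\Phi(y)=y\log y-y+1$ and $H=\ent(g)=\int\Phi(g)$, which we may assume finite. Put $s_j=2^js$ and split $g$ according to its size:
\[
g=1+f+\sum_{j\ge1}g_j,\qquad f=g\mathbf 1_{\{g\le e^s\}}-1,\qquad g_j=g\mathbf 1_{\{e^{s_{j-1}}<g\le e^{s_j}\}} .
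\]
Let $\pi_j=\int g_j$ and $\pi=\sum_j\pi_j\le1$. Since $\Phi(y)\ge\frac12y\log y$ for $y\ge e^2$,
\[
\sum_j\pi_js_j\le4H,\qquad\pi\le2\eta H .
\]

\emph{The large part.} Fix $j$ with $\pi_j>0$, and let $b_j=Pg_j\le e^{s_j}$. The density $g_j/\pi_j$ has entropy at most $\sigma_j=s_j+\log(1/\pi_j)$. By (a) and $y\log y\ge-1$,
\[
\int b_j\log_+(b_j/\pi_j)\le\pi_j(\eta\sigma_j+\eta s+1).
\]
For $0\le y\le e^{s_j}$ we have $\log_+y\le\frac{s_j}{\sigma_j}\log_+(y/\pi_j)$. Therefore
\[
\int b_j\log_+b_j\le\pi_j(\eta s_j+\eta s+1)\le2\eta\pi_js_j .
\]
Let $b=\sum_jb_j$. By convexity, $b\log_+b\le\sum_jb_j\log_+(2^jb_j)$. Since $\log2^j\le\eta s_j$, we get
\[
\int b\log_+b\le3\eta\sum_j\pi_js_j\le12\eta H .
\]

\emph{The bounded part.} We have $\Phi(y)\ge\frac12e^{-s}(y-1)^2$ on $[0,e^s]$, and $\Phi\ge1$ beyond. Hence $\int f^2\le2e^sH$. Since $\int f=-\pi$, assumption (b) gives
\[
\int(Pf)^2\le\pi^2+2e^{-s}H\le4\eta H .
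\]

\emph{Recombination.} We have $\Phi(1+z)\le z^2$ for $z\ge-1$, and $\Phi(1+z)\le z\log(1+z)$ for $z\ge0$. Use the first bound where $b\le|Pf|$ and the second elsewhere. This gives
\[
\Phi(Pg)=\Phi(1+Pf+b)\le4(Pf)^2+2b(\log3+\log_+b).
\]
Integrating, $\ent(Pg)\le(16+5+24)\eta H\le H/2$.
\end{proof}

\subsection{Conclusion}

Apply Lemma~\ref{lem:defective} repeatedly on time intervals of a fixed large length, on each of which the entropy is halved up to the error $2D$. Together with Lemma~\ref{lem:defect} and the monotonicity of the entropy, this gives \eqref{eq:KL2}.

For \eqref{eq:KL1}, take $s=C_1L^d\ell^4$, $T=C_2\ell^2s$ and $P=e^{T\mathcal L^*}$. If $C_1$ and then $C_2$ are large enough, Lemmas~\ref{lem:defect} and~\ref{lem:defective} give (a), and \eqref{eq:L2} gives (b). By Lemma~\ref{lem:tight}, the entropy is halved on every time interval of length $T=C_1C_2L^d\ell^6$. Since it is nonincreasing, \eqref{eq:KL1} follows.\qed

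\section{Open Questions}\label{sec:open}

\begin{enumerate}
\item Is the gap uniform in $a$ in dimension three? The logarithm enters through $\int G_1^3$, which is also the order of the variance of the smeared cubic force. We expect that removing it requires a corrector that exploits the oscillations of this force in time.
\item Can the factor $L^d$ be removed from \eqref{eq:KL1}? The rates in Theorem~\ref{thm:L2} and in \eqref{eq:KL2} are uniform in the volume, but Lemma~\ref{lem:tight} treats the defect as a single global quantity.
\item Our results concern the exact dynamics. What is the total cost once the flow is replaced by a Verlet integrator, with or without a Metropolis correction?
\item We keep $\lambda$ and $m$ fixed as $a\to0$. Near the critical point, and in dimension four, is the diffusive behaviour predicted in \cite{LS} correct?
\end{enumerate}

\begin{thebibliography}{99}\small
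\bibitem{BG} N. Barashkov and M. Gubinelli. A variational method for $\Phi^4_3$. \emph{Duke Math. J.} 169, 2020.
\bibitem{BD} R. Bauerschmidt and B. Dagallier. Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures. \emph{Comm. Pure Appl. Math.} 77, 2024.
\bibitem{BDNY} B. Bringmann, Y. Deng, A. Nahmod and H. Yue. Invariant Gibbs measures for the three dimensional cubic nonlinear wave equation. \emph{Invent. Math.} 236, 2024.
\bibitem{BFS} D. Brydges, J. Fr\"ohlich and T. Spencer. The random walk representation of classical spin systems and correlation inequalities. \emph{Comm. Math. Phys.} 83, 1982.
\bibitem{CLW} Y. Cao, J. Lu and L. Wang. On explicit $L^2$-convergence rate estimate for underdamped Langevin dynamics. \emph{Arch. Ration. Mech. Anal.} 247, 2023.
\bibitem{CFG} P. Cattiaux, M. Fathi and A. Guillin. Self-improvement of the Bakry--Emery criterion for Poincar\'e inequalities and Wasserstein contraction using variable curvature bounds. \emph{J. Math. Pures Appl.} 166, 2022.
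\bibitem{CGMZ} P. Cattiaux, A. Guillin, P. Monmarch\'e and C. Zhang. Entropic multipliers method for Langevin diffusion and weighted log Sobolev inequalities. \emph{J. Funct. Anal.} 277, 2019.
\bibitem{DMS} J. Dolbeault, C. Mouhot and C. Schmeiser. Hypocoercivity for linear kinetic equations conserving mass. \emph{Trans. Amer. Math. Soc.} 367, 2015.
\bibitem{DKPR} S. Duane, A. D. Kennedy, B. J. Pendleton and D. Roweth. Hybrid Monte Carlo. \emph{Phys. Lett. B} 195, 1987.
\bibitem{EL} A. Eberle and F. L\"orler. Non-reversible lifts of reversible diffusion processes and relaxation times. \emph{Probab. Theory Related Fields}, 2024.
\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50, 1976.
\bibitem{Gi} J. Ginibre. General formulation of Griffiths' inequalities. \emph{Comm. Math. Phys.} 16, 1970.
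\bibitem{GKOT} M. Gubinelli, H. Koch, T. Oh and L. Tolomeo. Global dynamics for the two-dimensional stochastic nonlinear wave equations. \emph{Int. Math. Res. Not.}, 2022.
\bibitem{GLWZ} A. Guillin, W. Liu, L. Wu and C. Zhang. The kinetic Fokker--Planck equation with mean field interaction. \emph{J. Math. Pures Appl.} 150, 2021.
\bibitem{KP} A. D. Kennedy and B. Pendleton. Cost of the generalised hybrid Monte Carlo algorithm for free field theory. \emph{Nuclear Phys. B} 607, 2001.
\bibitem{LL1} B. Li and J. Lu. Space-time log-Sobolev inequality and hypocoercive hypercontractivity for underdamped Langevin dynamics. arXiv:2605.25083, 2026.
\bibitem{LL2} B. Li and J. Lu. Space-time HWI inequalities and the Wasserstein current for kinetic equations. arXiv:2611.04831, 2026.
\bibitem{Lu} J. Lu. A sharp hypocoercive entropy decay estimate for underdamped Langevin dynamics. arXiv:2605.01933, 2026.
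\bibitem{LW} J. Lu and L. Wang. On explicit $L^2$-convergence rate estimate for piecewise deterministic Markov processes in MCMC algorithms. \emph{Ann. Appl. Probab.} 32, 2022.
\bibitem{LS} M. L\"uscher and S. Schaefer. Non-renormalizability of the HMC algorithm. \emph{J. High Energy Phys.}, 2011.
\bibitem{MW} P. Monmarch\'e and L. Wang. On the entropic convergence for piecewise deterministic samplers: speedup and obstruction. arXiv:2606.26086, 2026.
\bibitem{Ne} E. Nelson. A quartic interaction in two dimensions. In \emph{Mathematical Theory of Elementary Particles}, MIT Press, 1966.
\bibitem{OV} F. Otto and C. Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. \emph{J. Funct. Anal.} 173, 2000.
\bibitem{Ro} O. S. Rothaus. Analytic inequalities, isoperimetric inequalities and logarithmic Sobolev inequalities. \emph{J. Funct. Anal.} 64, 1985.
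\bibitem{RSS} S. Ryang, T. Saito and K. Shigemoto. Canonical stochastic quantization. \emph{Progr. Theoret. Phys.} 73, 1985.
\bibitem{Ta} M. Talagrand. Transportation cost for Gaussian and other product measures. \emph{Geom. Funct. Anal.} 6, 1996.
\bibitem{To} L. Tolomeo. Ergodicity for the hyperbolic $P(\Phi)_2$-model. arXiv:2310.02190, 2023.
\bibitem{TW} P. Tsatsoulis and H. Weber. Spectral gap for the stochastic quantization equation on the 2-dimensional torus. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54, 2018.
\bibitem{Vi} C. Villani. \emph{Topics in Optimal Transportation}. Amer. Math. Soc., 2003.
\end{thebibliography}

\end{document}
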